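\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\lw}{{\textstyle\bigwedge}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
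\DeclareMathOperator{\dist}{dist}

\title[Tca's with an isolated singularity]{Syzygies of twisted commutative algebras\\ with an isolated singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13E05, 13A50, 13D02, 47A13}

\begin{document}

\begin{abstract}
It is not known whether every finitely generated twisted commutative algebra over $\bC$ is noetherian, or even finitely presented. We show that such an algebra is finitely presented, and has finitely generated syzygies of all orders, if it is connected and smooth away from the origin. The generators may have any degrees. The same conclusion holds for modules that are locally free away from the origin. For an algebra generated in a single degree, the regularity of the first $i$ steps of the resolution is $O(\sqrt{i})$, which is optimal. The proof is analytic: it rests on an estimate for polynomial division in Fock space whose constants do not depend on the number of variables.
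\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sam and Snowden \cite{SS} proved that the twisted commutative algebras $\Sym(\bV \oplus \lw^2 \bV)$ and $\Sym(\bV \oplus \Sym^2 \bV)$ are noetherian. As in \cite{NSS1}, the main step is to show that enough modules satisfy property (FT), which asks that all $\Tor$ groups with the residue field have finite length. There, (FT) comes from injective resolutions in a generic category, and requires a detailed understanding of the algebra at hand. In this paper we find a different source of (FT), namely smoothness, which is available in every degree.

\subsection{Results on tca's}

We work over $\bC$. A {\bf twisted commutative algebra} (tca) is a commutative algebra in the category of polynomial functors. Fix a finite length polynomial functor $P$ with no constant term, and put $A=\Sym(P)$. Every finitely generated tca with $\bC$ in degree~0 is a quotient of such an algebra. The central question of the subject is whether $A$ is noetherian. This holds if and only if $\Tor^A_i(M,\bC)$ has finite length for every finitely generated module $M$ and every $i$.

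Draisma \cite{Dr} proved the topological version of this statement for all $P$. Noetherianity itself is proved in \cite{Sn1} for bounded tca's and in \cite{NSS1, NSS2, SS} for certain algebras generated in degrees at most two. The analogous statement for polynomial functors fails in positive characteristic \cite{Ga}. For general $P$, it is not even known that prime ideals of $A$ are finitely generated.

Let $R=A/I$. For each finite dimensional super vector space $E$ we have a graded supercommutative algebra $R(E)$. We say that $R$ has an {\bf isolated singularity} if every $R(E)$ is smooth away from the origin. We call a finitely generated $R$-module $M$ a {\bf bundle} if every $M(E)$ is locally free away from the origin. Neither definition assumes finite presentation, or any uniformity in $E$. Our main result is:

\begin{theorem} \label{thm:main}
Suppose that $R=A/I$ has an isolated singularity, and let $M$ be a bundle over $R$. There is a constant $C$ such that $\Tor^A_i(M,\bC)$ is concentrated in degrees $\le C(i+1)$ for all $i \ge 0$. In particular, $M$ satisfies {\rm (FT)} and the ideal $I$ is finitely generated.
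\end{theorem}

Thus the equations of the cones $\operatorname{Spec} R(\bC^n)$, and their syzygies of any fixed order, are generated in degrees bounded independently of $n$. The classical regularity bounds for smooth varieties, such as \cite{BEL}, grow with the codimension and do not give this. When the generators lie in one degree, the resolution is close to linear:

\begin{theorem} \label{thm:sqrt}
Suppose that $P$ is homogeneous of degree $d$ and $R=A/I$ has an isolated singularity. There is a constant $C$ such that $\Tor^A_i(R,\bC)$ is concentrated in degrees $\le d(i+C\sqrt{i})$ for all $i \ge 0$.
\end{theorem}

The square root cannot be improved (\S \ref{ss:sharp}). The algebras covered by these theorems are plentiful: for instance, one can start with the projective space of forms of any degree and repeatedly blow up smooth equivariant centers (\S \ref{ss:ex}). We also obtain:

\begin{corollary} \label{cor:main}
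Suppose that $R=A/I$ has an isolated singularity.
\begin{enumerate}
\item If the cokernel of a map of bundles is a bundle, then its kernel is finitely generated.
\item Let $k \ge 1$, and let $J \supset I^k$ be an ideal that agrees with $I^k$ away from the origin. Then $A/J$ satisfies {\rm (FT)}. In particular, the saturation of $I^k$ is finitely generated.
\end{enumerate}
\end{corollary}

These results fall short of noetherianity. They prove the expected finiteness, in all degrees, for modules that are non-singular away from the origin. They do not treat modules with other singularities, and we do not prove that $R$ itself is noetherian.

\subsection{The analytic estimate}

Give $A(\bC^n)$ the Fock inner product, in which the adjoint of multiplication by a variable is $\hbar$ times the corresponding partial derivative. In degree $b$ we take $\hbar \approx 1/b$. An ideal is not closed under differentiation. However, we show in Theorem~\ref{thm:tame} that a finitely generated ideal $I$ defining an isolated singularity nearly is: for $y \in I$, the rescaled gradient of $y$ lies within $O(\hbar^{1/2})\|y\|$ of $P \otimes I$, uniformly in $n$. The same holds for the relations of a finitely presented bundle. We use this twice:
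\begin{itemize}
\item The de Rham homotopy on the Koszul complex of $A$ nearly descends to the quotient, which forces the Koszul homology to vanish in large degrees.
\item Euler's formula nearly descends as well, which forces the socle to vanish in large degrees.
\end{itemize}
The second point allows us to pass from a finitely presented approximation of $M$ to $M$ itself.

Estimates of this kind are familiar in operator theory, where they express essential normality of quotient modules; see Arveson \cite{Ar}. Their connection with bounded division is due to Shalit \cite{Sh}, and commutation identities like Lemma~\ref{lem:wick} were used for principal ideals by Guo and Wang \cite{GW}. For a fixed number of variables, essential normality was proved for cones over smooth varieties in \cite{EE}, and proofs for all homogeneous ideals have recently appeared in \cite{BD, DFT}. We do not use these results, since we need constants independent of the number of variables. The use of a Laplacian to kill homology follows Garland's method \cite{Gar} and the $\delta$-estimate for Spencer cohomology \cite{Sp}. The local arguments of \S \ref{s:loc} use shifts as in \cite{Dr}. Smoothness of $\GL$-varieties is studied in \cite{CDS}.

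\subsection{Open problems}

\begin{itemize}
\item Does the estimate of Theorem~\ref{thm:tame}(b) hold for every finitely generated submodule of a free module? By Lemma~\ref{lem:koszul}, this would imply that $A$ is coherent.
\item Is a tca with an isolated singularity noetherian?
\item Does (FT) descend along an equivariant resolution of singularities?
\end{itemize}

\subsection{Outline}

In \S \ref{s:bg}, we collect facts about polynomial functors and superalgebras. In \S \ref{s:loc}, we convert smoothness into finitely many identities between maps of free modules. In \S \ref{s:est}, we prove the analytic estimate, and in \S \ref{s:app} we deduce the main theorems. In \S \ref{s:further}, we give examples.

\subsection{Notation}

\begin{description}
\item[$P$] a finite length polynomial functor, concentrated in degrees $1, \ldots, d$
\item[$A$] the tca $\Sym(P)$, with $\fm$ its ideal of positive degree elements
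\item[$E$] a finite dimensional super vector space
\item[$E_0$] the super vector space $\bC^{d|d}$
\item[$X(E)$] the set of points of $R(E)$, where $R=A/I$
\item[$\mu^c$] the multiplication map $P^{\otimes c} \otimes M \to M$ of an $A$-module, with $\mu=\mu^1$
\end{description}

\section{Background} \label{s:bg}

\subsection{Polynomial functors}

A polynomial functor is a direct sum of Schur functors $\bS_{\lambda}$, graded by putting $\bS_{\lambda}$ in degree $|\lambda|$. These form a semi-simple tensor category. Evaluation on a super vector space $E$ is an exact tensor functor. For a polynomial functor $F$, we can write
\[
F(E \oplus V)=\bigoplus_{\lambda} F^{\lambda}(E) \otimes \bS_{\lambda}(V)
\]
with polynomial functors $F^{\lambda}$. Thus $F(E \oplus -)$ is a polynomial functor with super multiplicity spaces. If such a functor vanishes on all ordinary spaces then it vanishes on all super spaces.

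For $U$ of finite length, let $\uHom(U,F)$ be the polynomial functor whose value on $E$ is the super space of natural transformations $U \to F(E \oplus -)$. Thus $\uHom(\bS_{\lambda},F)=F^{\lambda}$. Taking $E=V$ and applying the addition map $V \oplus V \to V$ gives a map
\[
\ev \colon U \otimes \uHom(U,F) \to F.
\]
If $M$ is a module over a tca $R$ then so is $\uHom(U,M)$, by means of $R(E) \to R(E \oplus V)$, and $\ev$ is $R$-linear.

A {\bf free} $R$-module will mean one of the form $U \otimes R$ with $U$ of finite length. Free modules are projective. Each graded piece of a finitely generated $A$-module has finite length.

\subsection{Smooth superalgebras} \label{ss:smooth}

Let $B$ be a finitely generated supercommutative algebra. A {\bf point} of $B$ is a homomorphism $p \colon B \to \bC$; we write $\fm_p$ for its kernel and $B_p$ for the local ring. We say that $B$ is {\bf smooth} at $p$ if $\gr_{\fm_p}(B)$ is the free supercommutative algebra on $\fm_p/\fm_p^2$. We will use the following standard facts.
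\begin{enumerate}
\item \label{sm:conormal} Suppose that $B=B'/J$ with $B'$ free supercommutative, and that $B$ is smooth at $p$. Then $J$ is generated at $p$ by part of a coordinate system. Hence
\[
0 \to J/J^2 \to B \otimes_{B'} \Omega_{B'} \to \Omega_B \to 0
\]
becomes an exact sequence of free modules at $p$.
\item \label{sm:graded} Let $S=\bigoplus_{j \ge 0} S_j$ be a noetherian graded superalgebra with $S_0$ local with residue field $\bC$, and let $\fn$ be its homogeneous maximal ideal. A graded module that vanishes at $\fn$ is zero. Hence if a finitely generated graded module is free at $\fn$, then any minimal set of homogeneous generators is a basis.
\item \label{sm:poly} If, moreover, $S$ is smooth at $\fn$, then $S$ is a free supercommutative algebra over $S_0$. Indeed, a minimal set of homogeneous algebra generators gives a surjection $S_0[y] \to S$. It is bijective on cotangent spaces, and thus on associated graded rings, by smoothness. Its kernel therefore vanishes at $\fn$, and is zero by (\ref{sm:graded}).
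\end{enumerate}

\subsection{Modules supported at the origin}

The {\bf origin} is the point of $A(E)$ with kernel $\fm(E)$. A point $p$ of $A(E)$ gives a point $(p,0)$ of $A(E \oplus V)$ through the projection $E \oplus V \to E$. We say that an $A$-module $M$ is {\bf supported at the origin} if $M(E)_p=0$ for all $E$ and all $p \ne 0$.

We rely on the following theorem of Snowden \cite[\S 3]{Sn2}: if $U$ is a finite length subfunctor of a tca and every element of $U(E)$ is nilpotent for every $E$, then $U^c=0$ for some $c$.

\begin{proposition} \label{prop:null}
We have the following:
\begin{enumerate}
\item If $J \subset A$ is an ideal such that no $J(E)$ has a zero other than the origin, then $\fm^c \subset J$ for some $c$.
\item If $M$ is supported at the origin, then every finite length subfunctor $U$ of $M$ is killed by a power of $\fm$.
\end{enumerate}
\end{proposition}

\begin{proof}
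(a) Apply Snowden's theorem to the image of $P$ in $A/J$.

(b) Let $J$ be the kernel of the map $A \to \uHom(U,M)$ given by multiplication. Then $J$ is an ideal and $JU=0$. If $U$ has degree $\le u$, then $J(E)$ is the annihilator in $A(E)$ of the finite dimensional subspace $U(\bC^u)$ of $M(E \oplus \bC^u)$. It therefore contains a power of $\fm(E)$, and (a) applies.
\end{proof}

\begin{proposition} \label{prop:test}
Let $M$ be a subquotient of a free $A$-module. Suppose that $M(E_0 \oplus V)$ vanishes at $(p,0)$ for all super spaces $V$ and all points $p \ne 0$ of $A(E_0)$. Then $M$ is supported at the origin.
\end{proposition}

\begin{proof}
The $A(E)$-module $M(E)$ is finitely generated, so its support is closed. The support is also stable under even automorphisms of $E$. Suppose it contains $q \ne 0$. Since $M(E)$ is a quotient of $M(E \oplus E')$, we are free to enlarge $E$. Some weight vector of $P(E)$ does not vanish at $q$, and it involves at most $d$ basis vectors of $E$. We can thus write $E=E_0 \oplus V$ in such a way that the restriction $p$ of $q$ to $A(E_0)$ is non-zero. Scaling $V$ by $t$ and letting $t \to 0$ shows that $(p,0)$ is in the support, a contradiction.
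\end{proof}

\section{The local structure of bundles} \label{s:loc}

\subsection{Statement of results}

Fix a quotient $R=A/I$. We prove three statements. The first provides finitely presented approximations.

\begin{proposition} \label{prop:approx}
We have the following:
\begin{enumerate}
\item Let $F_0/K$ be a bundle, with $F_0$ a free $R$-module. There is a finitely generated $K' \subset K$ such that $K/K'$ is supported at the origin.
\item If $R$ has an isolated singularity, there is a finitely generated ideal $I' \subset I$ such that $I/I'$ is supported at the origin.
\end{enumerate}
\end{proposition}

The second says that a presentation of a bundle has a generalized inverse, up to a power of $\fm$.

\begin{proposition} \label{prop:inverse}
Let $\alpha \colon F_1 \to F_0$ be a map of free $R$-modules whose cokernel is a bundle. For some $c$, there is an $R$-linear map $\beta \colon P^{\otimes c} \otimes F_0 \to F_1$ such that
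\[
\alpha \circ \beta \circ (1 \otimes \alpha)=\alpha \circ \mu^c.
\]
\end{proposition}

The third produces the bundles that we use to control socles.

\begin{proposition} \label{prop:hom}
Suppose that $R$ has an isolated singularity. If $M$ is a bundle that is finitely presented over $A$, then so is $\uHom(P,M)$.
\end{proposition}

\subsection{Splitting at a point}

Fix $E$ and a point $p \ne 0$ of $X(E)$. For an $R$-module $N$, define a polynomial functor $N^p$ by
\[
N^p(V)=R(E)_p \otimes_{R(E)} N(E \oplus V).
\]
This is a module over $S=R^p$. We grade by the degree in $V$. Then $S_0=R(E)_p$ is local, and the homogeneous maximal ideal $\fn$ of $S$ corresponds to $(p,0)$.

\begin{lemma} \label{lem:local}
Let $M=F_0/K$ be a bundle, with $F_0$ a free $R$-module.
\begin{enumerate}
\item There is a map $\alpha \colon F_1 \to K$ from a free $R$-module such that $\alpha^p$ is surjective.
\item For any such $\alpha$, there is an even $h \in R(E)$ with $h(p) \ne 0$ and an $R(E \oplus -)$-linear map $\beta \colon F_0(E \oplus -) \to F_1(E \oplus -)$ with $\alpha \beta \alpha=h\alpha$.
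\end{enumerate}
\end{lemma}

\begin{proof}
Put $\overline{M}=M^p/\fn M^p$. By semi-simplicity we can choose a section $\overline{M} \to M^p$, and we obtain a map $S \otimes \overline{M} \to M^p$. It is an isomorphism on each $\bC^n$ by \S \ref{ss:smooth}(\ref{sm:graded}), since $M(E \oplus \bC^n)$ is free at $(p,0)$. Thus $M^p$ is projective. It follows that $K^p$ is a summand of $F_0^p$, and so is finitely generated and projective. As $K$ is the union of its finitely generated submodules, (a) follows.

Composing a projection $F_0^p \to K^p$ with a section of $\alpha^p$ gives a map $\beta \colon F_0^p \to F_1^p$ with $\alpha\beta\alpha=\alpha$. The modules $F_j(E \oplus -)$ are freely generated by functors of finite length. We can therefore clear denominators, first in $\beta$ and then in this identity, which proves (b).
\end{proof}

\subsection{Proofs of the propositions}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
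(a) Let $p \in X(E_0)$ be non-zero, and take $\alpha$, $\beta$, $h$ as in Lemma~\ref{lem:local}. Multiplying $h$ and $\beta$ by a further element, we may assume that the open set $h \ne 0$ of $X(E_0)$ is connected and avoids the origin. The spectrum of $R(E_0 \oplus V)[1/h]$ then has the same two properties, since idempotents in a non-negatively graded ring have degree~0.

Over this ring, $\alpha\beta/h$ is an idempotent with the same image as $\alpha$, so $\coker(\alpha)$ is locally free. It surjects onto the locally free module $F_0/K$, and hence the kernel $K/\im(\alpha)$ is locally free. This kernel vanishes at $(p,0)$, and so it vanishes wherever $h \ne 0$.

Finitely many of these open sets cover $X(E_0) \setminus \{0\}$. Let $K'$ be the sum of the images of the corresponding maps $\alpha$, and apply Proposition~\ref{prop:test} to $K/K'$.

(b) Let $D \colon A \to P \otimes A$ be the universal derivation. The module $\Omega_R=(P \otimes R)/R \cdot D(I)$ is a bundle. By (a), there is a finite length $W \subset I$ such that $D(W)$ generates $R \cdot D(I)$ away from the origin. Enlarge $W$ so that $W(E_0)$ generates $I(E_0)$, and let $I'$ be the ideal generated by $W$.

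At a non-zero point of any $X(E)$ we have $I=I'+I^2$ by \S \ref{ss:smooth}(\ref{sm:conormal}), and so $I=I'$ there by Nakayama's lemma. If $p$ is a point of $A(E_0)$ outside $X(E_0)$, then $I'$ is the unit ideal at $(p,0)$. Thus Proposition~\ref{prop:test} applies to $I/I'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Write $F_j=U_j \otimes R$. An element $\theta$ of $\uHom(U_0,F_1)(E)$ extends to $R(V)$-linear maps $F_0(V) \to F_1(E \oplus V)$. Let $Z$ be the kernel of the $A$-linear map
\[
A \oplus \uHom(U_0,F_1) \to \uHom(U_1,F_0), \qquad (h,\theta) \mapsto (h\alpha-\alpha\theta\alpha)|_{U_1}.
\]
The image $J$ of $Z$ in $A$ is an ideal containing $I$. Lemma~\ref{lem:local}(b) shows that $J(E)$ has no zero in $X(E) \setminus \{0\}$. Thus $J$ contains $\fm^c$ for some $c$, by Proposition~\ref{prop:null}(a).

By semi-simplicity, the multiplication map $P^{\otimes c} \to J$ lifts to $Z$. The second component of this lift, combined with $\ev$, is a map $P^{\otimes c} \otimes U_0 \to F_1$. Let $\beta$ be its $R$-linear extension. Taking $E=V$ in the equation defining $Z$ and applying the addition map gives the required identity.
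\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hom}]
We have $A(E \oplus V)=A(E) \otimes \Sym(P^+(E,V))$, where $P^+$ is the part of $P(E \oplus V)$ of positive degree in $V$. Only finitely many symmetric powers of $P^+$ contribute in $V$-degree $\le d$. Hence $\uHom(P,-)$ takes free $A$-modules to free $A$-modules. Being exact, it preserves finite presentation.

Now let $p \in X(E)$ be non-zero. By \S \ref{ss:smooth}(\ref{sm:graded}) and (\ref{sm:poly}), $M^p(\bC^d)$ is a free module over a free supercommutative $R(E)_p$-algebra. Its graded pieces are thus finite free $R(E)_p$-modules. The localization of $\uHom(P,M)(E)$ at $p$ is $\Hom_{\GL_d}(P(\bC^d),M^p(\bC^d))$. This is a summand of a finite sum of those graded pieces, and is therefore free.
\end{proof}

\section{The analytic estimate} \label{s:est}

\subsection{Statement of results}

Embed each finite length polynomial functor $U$ in a finite sum of tensor powers, using the product embedding for tensor products. This gives $U(\bC^n)$ a Hermitian inner product for which distinct degrees are orthogonal. By Schur--Weyl duality, a map of finite length functors is the restriction of a fixed matrix of linear combinations of permutations. \emph{Its operator norm is therefore bounded independently of $n$.}

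Let $\{x_k\}$ be a homogeneous orthonormal basis of $P(\bC^n)$, and let $\hbar>0$. We give $A(\bC^n)=\bC[x_k]$ the inner product in which monomials are orthogonal and $\|x^a\|^2=\hbar^{|a|}a!$. The adjoint of multiplication by $x_k$ is then $\hbar\partial_k$. A free $A$-module $F=U \otimes A$ receives the tensor product inner product. In all statements about norms, functors are evaluated on $\bC^n$, which we omit from the notation. Define
\[
\nabla \colon F \to P \otimes F, \qquad \nabla v=\hbar \sum_k x_k \otimes \partial_k v.
\]
This is the adjoint of $\mu$, and it preserves degree.

We work in the degree $b$ piece of free modules, where $\epsilon \le \hbar b \le 1$ and $\epsilon>0$ is arbitrary but fixed. \emph{Constants implied by $O(\cdot)$ may depend on $\epsilon$ and on the functors and maps under discussion, but never on $n$, $b$, or $\hbar$.}

We call a submodule $K$ of a free $A$-module {\bf tame} if, for every $\epsilon$, we have
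\[
\dist(\nabla y, P \otimes K)=O(\hbar^{1/2})\|y\| \qquad \text{for all } y \in K_b.
\]
The following is the main theorem of this section:

\begin{theorem} \label{thm:tame}
Suppose that $I$ is finitely generated and $R=A/I$ has an isolated singularity.
\begin{enumerate}
\item For $y \in I_b$ we have $\dist(\nabla y, P \otimes I)^2 \le \hbar(1+O(\hbar))\|y\|^2$. In particular, $I$ is tame.
\item If $F$ is a free $A$-module and $K \subset F$ is a finitely generated submodule such that $F/K$ is a bundle over $R$, then $K$ is tame.
\end{enumerate}
\end{theorem}

We will see that $\|\nabla\| \le 1$. Both assertions are therefore trivial for bounded $b$, and in proving them we may assume that $\hbar$ is small.

\subsection{Operators on free modules}

For an $A$-linear map $\phi \colon F \to F'$ of free modules, let $D\phi \colon F \to P \otimes F'$ be the $A$-linear map obtained by differentiating its matrix entries. Its iterates are $D^r\phi \colon F \to P^{\otimes r} \otimes F'$. The Leibniz rule reads
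\begin{equation} \label{eq:leibniz}
\nabla\phi=(1 \otimes \phi)\nabla+\hbar\, D\phi.
\end{equation}
Let $\delta \colon P \to P$ be multiplication by the degree, and put $\sigma=(\hbar b)^{-1}(\delta \otimes 1)\nabla$ in degree $b$. Iterating gives $\sigma^c \colon F \to P^{\otimes c} \otimes F$. This is an approximate section of multiplication that nearly commutes with all module maps:

\begin{lemma} \label{lem:calc}
Fix $\phi$ and $c$. In degree $b$ we have the following estimates in operator norm:
\begin{enumerate}
\item $\phi=O(1)$ and $\sigma^c=O(1)$.
\item $\sigma^c\phi=(1 \otimes \phi)\sigma^c+O(\hbar)$.
\item $\mu^c\sigma^c=1+O(\hbar)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu=\sum_k x_k\partial_k$. Then $\mu\mu^*=\hbar\nu$, which is at most $\hbar b \le 1$ since the variables have positive degree. Thus $\mu$ and $\nabla$ have norm at most~1. Any $\phi \colon U \otimes A \to U' \otimes A$ is a finite sum of maps $\mu^r \circ (\phi_r \otimes 1)$, where $\phi_r \colon U \to P^{\otimes r} \otimes U'$ is a map of finite length functors. This proves (a). Statement (b) follows from \eqref{eq:leibniz} and (a) by induction on $c$. By Euler's formula, $\mu\sigma$ acts on $U_j \otimes A_{b-j}$ by the scalar $(b-j)/b$. This gives (c) for $c=1$, and the general case follows by induction.
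\end{proof}

\begin{lemma} \label{lem:iterate}
Let $K \subset F$ be tame. Then $U \otimes K \subset U \otimes F$ is tame for $U$ of finite length. Moreover, for fixed $c$ and $y \in K_b$,
\[
\dist(\sigma^c y, P^{\otimes c} \otimes K)=O(\hbar^{1/2})\|y\|.
\]
\end{lemma}

\begin{proof}
Expand an element of $(U \otimes K)_b$ in a homogeneous orthonormal basis of $U$. The coefficients have degree at least $b/2$ when $b$ is large, so the first statement follows from the tameness of $K$ with $\epsilon/2$ in place of $\epsilon$. For the second, project $\sigma^{c-1}y$ orthogonally to $P^{\otimes (c-1)} \otimes K$, and use the first statement, the bound $\sigma=O(1)$, and induction on $c$.
\end{proof}

\subsection{A commutation identity}

Let $f \colon W \otimes A \to A$ be $A$-linear, with $W$ of finite length. Write $f_W \colon W \otimes W \otimes A \to W \otimes A$ for $1 \otimes f$.

\begin{lemma} \label{lem:wick}
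If $g \in (W \otimes A)_b$ is orthogonal to $\ker(f)$, then
\[
\|f_W^* g\|^2=\sum_{r \ge 0} \frac{(-\hbar)^r}{r!}\, \|D^r f(g)\|^2.
\]
Consequently,
\begin{equation} \label{eq:wick}
\|f(g)\|^2=\|f_W^*g\|^2+\hbar\|Df(g)\|^2+O(\hbar^2)\|g\|^2.
\end{equation}
\end{lemma}

\begin{proof}
In an orthonormal basis of $W$, write $g=(g_i)$ and $f(g)=\sum_i f_ig_i$. We regard the polynomials $f_i$ as multiplication operators. Then
\[
f_i f_j^*=\sum_a \frac{(-\hbar)^{|a|}}{a!}\,(\partial^a f_j)^*(\partial^a f_i),
\]
where $a$ runs over multi-indices. This follows by comparing coefficients in the formal identity $e^{s \cdot x}e^{\hbar t \cdot \partial}=e^{-\hbar s \cdot t}e^{\hbar t \cdot \partial}e^{s \cdot x}$. Apply both sides to $g_i$, pair with $g_j$, and sum over $i$ and $j$. We obtain
\[
\sum_{i,j}\langle f_j^*g_i, f_i^*g_j\rangle=\sum_a \frac{(-\hbar)^{|a|}}{a!}\Big\|\sum_i(\partial^af_i)g_i\Big\|^2=\sum_{r \ge 0} \frac{(-\hbar)^r}{r!}\|D^rf(g)\|^2.
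\]
Since $g$ is orthogonal to $\ker(f)$, we have $g_i=f_i^*v$ for some $v \in A_b$. The operators $f_i^*$ commute, so $f_j^*g_i=f_i^*g_j$. The left side is therefore $\sum_{i,j}\|f_j^*g_i\|^2=\|f_W^*g\|^2$. Finally, \eqref{eq:wick} follows from Lemma~\ref{lem:calc}(a), as only finitely many $D^rf$ are non-zero.
\end{proof}

\subsection{Proof of the theorem}

Assume the hypotheses of Theorem~\ref{thm:tame}, and choose $f \colon W \otimes A \to A$ with image $I$. Smoothness enters through the next lemma.

\begin{lemma} \label{lem:jacobian}
For some $c$ there are $A$-linear maps of free modules $\beta$, $\eta$, $\zeta$ such that
\[
\mu^c=\beta \circ (1 \otimes Df)+f_W \circ \eta+\zeta, \qquad f \circ \zeta=0,
\]
the first identity being one of maps $P^{\otimes c} \otimes W \otimes A \to W \otimes A$.
\end{lemma}

\begin{proof}
The reduction of $Df$ modulo $I$ has cokernel $\Omega_R$, which is a bundle. Let $\beta$ be a lift to $A$ of the map provided by Proposition~\ref{prop:inverse}, and put $\gamma=\mu^c-\beta(1 \otimes Df)$. Then $Df \circ \gamma$ vanishes modulo $I$. Hence the image of $f\gamma$ in $I/I^2$ lies in the kernel of $D \colon I/I^2 \to P \otimes R$. This kernel is supported at the origin by \S \ref{ss:smooth}(\ref{sm:conormal}). By Proposition~\ref{prop:null}(b), the image of $f\gamma$ in $I/I^2$ is killed by $\fm^e$ for some $e$.

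Replace $c$, $\beta$, $\gamma$ by $c+e$, $\mu^e(1 \otimes \beta)$, $\mu^e(1 \otimes \gamma)$. Then $f\gamma$ takes values in $I^2$, which is the image of $f \circ f_W$. By projectivity, $f\gamma=ff_W\eta$ for some $\eta$. Take $\zeta=\gamma-f_W\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
(a) Write $y=f(g)$ with $g$ orthogonal to $\ker(f)$. Apply the identity of Lemma~\ref{lem:jacobian} to $\sigma^cg$ and pair with $g$. The term involving $\zeta$ drops out. By Lemma~\ref{lem:calc}, we find
\[
\|g\|^2=\langle \beta\sigma^cDf(g), g\rangle+\langle \eta\sigma^cg, f_W^*g\rangle+O(\hbar)\|g\|^2.
\]
For small $\hbar$ this gives $\|g\|^2 \le O(1)\big(\|Df(g)\|^2+\|f_W^*g\|^2\big)$. Multiplying by $\hbar$ and using \eqref{eq:wick}, we obtain
\[
\hbar\|g\|^2 \le O(1)\|y\|^2+O(\hbar^2)\|g\|^2.
\]
Thus $\hbar\|g\|^2=O(1)\|y\|^2$. Substituting this into the error term of \eqref{eq:wick} yields
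\[
\hbar\|Df(g)\|^2 \le (1+O(\hbar))\|y\|^2.
\]
By \eqref{eq:leibniz}, $\nabla y$ is congruent to $\hbar\,Df(g)$ modulo $P \otimes I$, and the result follows.

(b) Let $\alpha \colon F_1 \to F$ be a map of free $A$-modules with image $K$, and put $L=\alpha^{-1}(IF)$. By Proposition~\ref{prop:inverse}, there is an $A$-linear map $\beta \colon P^{\otimes c} \otimes F \to F_1$ such that $\mu^c-\beta(1 \otimes \alpha)$ takes values in $L$.

Given $y \in K_b$, write $y=\alpha(u)+y'$ with $u$ orthogonal to $L$ and $y' \in IF$. Then $\|y'\| \le \|y\|+O(1)\|u\|$. By Lemma~\ref{lem:calc},
\begin{align*}
\|u\|^2 &= \langle \beta(1 \otimes \alpha)\sigma^cu, u\rangle+O(\hbar)\|u\|^2 \\
&= \langle \beta\sigma^cy, u\rangle-\langle \beta\sigma^cy', u\rangle+O(\hbar)\|u\|^2.
\end{align*}
By (a) and Lemma~\ref{lem:iterate}, $IF$ is tame, and $\sigma^cy'$ lies within $O(\hbar^{1/2})\|y'\|$ of $P^{\otimes c} \otimes IF$. The map $\beta$ carries this subspace into $IF_1 \subset L$, which is orthogonal to $u$. We conclude that
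\[
\|u\| \le O(1)\|y\|+O(\hbar^{1/2})\|u\|.
\]
Hence $\|u\|$ and $\|y'\|$ are both $O(1)\|y\|$. Now \eqref{eq:leibniz} gives
\[
\nabla y=(1 \otimes \alpha)\nabla u+\hbar\,D\alpha(u)+\nabla y'.
\]
The first term lies in $P \otimes K$, and the second has norm $O(\hbar)\|y\|$. The third is within $O(\hbar^{1/2})\|y\|$ of $P \otimes IF \subset P \otimes K$. Thus $K$ is tame.
\end{proof}

\section{Applications to tca's} \label{s:app}

\subsection{Koszul homology}

Let $K$ be a submodule of a free $A$-module $F$. The groups $\Tor^A_{\bullet}(F/K,\bC)$ are computed by the quotient of the Koszul complex $\lw^{\bullet}P \otimes F$ by $\lw^{\bullet}P \otimes K$. We declare the wedge monomials in the $x_k$ to be orthonormal. The differential is $\kappa=\sum_k \iota_k \otimes x_k$, where $\iota_k$ is contraction. The usual commutation relations give
\begin{equation} \label{eq:laplace}
\kappa\kappa^*+\kappa^*\kappa=\hbar(\nu+i) \qquad \text{on } \lw^iP \otimes F,
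\end{equation}
where $\nu=\sum_k x_k\partial_k$ as before.

\begin{lemma} \label{lem:harmonic}
Suppose that $\Tor^A_i(F/K,\bC)_b$ is non-zero on $\bC^n$, and let $\hbar>0$. Let $\lambda \ge 0$ be such that $\dist(\nabla y,P \otimes K) \le \lambda\|y\|$ for all homogeneous $y \in K$ of the degrees that occur in $(\lw^{i-1}P \otimes K)_b$. Then there is a unit vector $v \in (\lw^iP \otimes F)_b$ with
\[
\hbar\langle(\nu+i)v,v\rangle \le i\lambda^2.
\]
\end{lemma}

\begin{proof}
Choose a unit vector $v$ with $\kappa v \in \lw^{i-1}P \otimes K$ that is orthogonal to $\im(\kappa)+\lw^iP \otimes K$. Then $\kappa^*v=0$, so $\hbar\langle(\nu+i)v,v\rangle=\|\kappa v\|^2$ by \eqref{eq:laplace}.

Let $\tilde{v} \in \lw^{i-1}P \otimes P \otimes F$ be the vector whose coefficient of $x_k$ is $\iota_kv$. Then $\|\tilde{v}\|^2=i$ and $\kappa v=(1 \otimes \mu)\tilde{v}$. Moreover, $\tilde{v}$ is orthogonal to $\lw^{i-1}P \otimes P \otimes K$. Therefore
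\[
\|\kappa v\|^2=\langle \tilde{v},(1 \otimes \nabla)\kappa v\rangle \le \sqrt{i}\,\lambda\,\|\kappa v\|,
\]
which gives the result.
\end{proof}

\begin{lemma} \label{lem:koszul}
If $K$ is tame, there is a constant $C$ such that $\Tor^A_i(F/K,\bC)$ is concentrated in degrees $\le C(i+1)$ for all $i$.
\end{lemma}

\begin{proof}
Say $F$ is generated in degrees $\le e$. Suppose that $\Tor^A_i(F/K,\bC)_b \ne 0$ with $b>2di$, and take $\hbar=1/b$. The degrees in Lemma~\ref{lem:harmonic} lie between $b/2$ and $b$. We may thus take $\lambda^2=C'\hbar$, with $C'$ independent of $n$, $b$, and $i$. Since $P$ has degree at most $d$, we have $\nu+i \ge (b-e)/d$ on $(\lw^iP \otimes F)_b$. Hence $b \le e+dC'i$.
\end{proof}

\subsection{Submodules supported at the origin}

\begin{lemma} \label{lem:socle}
Suppose that $I$ is finitely generated and $R=A/I$ has an isolated singularity. Let $M$ be a finitely presented bundle over $R$. Then every submodule $T$ of $M$ supported at the origin has finite length.
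\end{lemma}

\begin{proof}
Put $N=\uHom(P,M)$. Multiplication $P(V) \otimes M(E) \to M(E \oplus V)$ defines an $R$-linear map $\rho \colon M \to N$, and we have $\ev \circ (1 \otimes \rho)=\mu$. We claim that $\rho$ is injective in all large degrees.

Write $M=F/K$ and $N=F'/K'$ with $F$ and $F'$ free over $A$. By Proposition~\ref{prop:hom} and Theorem~\ref{thm:tame}, $K'$ is tame. Lift $\rho$ and $\ev$ to $A$-linear maps $\phi \colon F \to F'$ and $\psi \colon P \otimes F' \to F$. Then $\psi(P \otimes K') \subset K$, and $\psi(1 \otimes \phi)-\mu$ takes values in $K$.

An element of $\ker(\rho)$ of degree $b$ is represented by a vector $z \in F_b$ orthogonal to $K$ with $\phi(z) \in K'$. Take $\hbar=1/b$. By Lemma~\ref{lem:calc},
\[
\|z\|^2=\langle \psi(1 \otimes \phi)\sigma z, z\rangle+O(\hbar)\|z\|^2=\langle \psi\sigma\phi(z), z\rangle+O(\hbar)\|z\|^2.
\]
As $K'$ is tame, $\sigma\phi(z)$ lies within $O(\hbar^{1/2})\|z\|$ of $P \otimes K'$, whose image under $\psi$ is orthogonal to $z$. Thus $\|z\|^2=O(\hbar^{1/2})\|z\|^2$. This forces $z=0$ once $b \ge b_0$, where $b_0$ does not depend on $n$. The claim follows.

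Now suppose that $T_b \ne 0$ for some $b \ge b_0$. By Proposition~\ref{prop:null}(b), there is a largest $c$ such that $T'=\fm^cT_b$ is non-zero. Then $\fm T'=0$, and so $\rho(T')=0$. But $T'$ lies in degrees $\ge b_0$, which contradicts the claim. Hence $T$ is concentrated in degrees $<b_0$, and has finite length.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $I' \subset I$ be as in Proposition~\ref{prop:approx}(b), and put $R'=A/I'$. The map $R' \to R$ is an isomorphism away from the origin. Thus $R'$ has an isolated singularity, and $M$ is a bundle over $R'$. Proposition~\ref{prop:approx}(a), applied over $R'$, gives an exact sequence
\[
0 \to T \to M' \to M \to 0
\]
in which $M'$ is a finitely presented bundle over $R'$ and $T$ is supported at the origin.

By Lemma~\ref{lem:socle}, $T$ has finite length. The Koszul complex then shows that $\Tor^A_i(T,\bC)$ is concentrated in degrees $\le di+C_0$ for some $C_0$. By Theorem~\ref{thm:tame}(b) and Lemma~\ref{lem:koszul}, $M'$ satisfies a bound of the stated form. The long exact sequence in $\Tor$ now gives the bound for $M$. Each graded piece of $\Tor^A_i(M,\bC)$ has finite length, so $M$ satisfies (FT). Taking $M=R$ and $i=1$, we see that $I$ is finitely generated.
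\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
By Theorem~\ref{thm:main}, $I$ is finitely generated, so Theorem~\ref{thm:tame}(a) applies to it. Suppose that $\Tor^A_i(R,\bC)$ is non-zero in degree $d(i+j)$, and take $\hbar=1/(d(j+1))$. The only degree that occurs in Lemma~\ref{lem:harmonic} is $d(j+1)$, so we may take $\lambda^2=\hbar(1+C'\hbar)$ with $C'$ independent of $n$, $i$, and $j$. As $\nu=j$ on $\lw^iP \otimes \Sym^jP$, we get $j+i \le i(1+C'\hbar)$. In other words, $dj(j+1) \le C'i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) Away from the origin, the image of the map is the kernel of a surjection of locally free modules. It is therefore a bundle, and is finitely presented by Theorem~\ref{thm:main}. The result follows.

(b) Since $I$ is finitely generated, so is $(I^j+J)/(I^{j+1}+J)$. For $j<k$ this module agrees with $I^j/I^{j+1}$ away from the origin, and is thus a bundle. Hence $A/J$ has a finite filtration by bundles, and Theorem~\ref{thm:main} applies to each of them.
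\end{proof}

\section{Further remarks} \label{s:further}

\subsection{Examples} \label{ss:ex}

Suppose that $R$ is generated in a single degree, and regrade it so that this degree is~1. The complement of the origin in $\operatorname{Spec} R(E)$ is a $\mathbf{G}_m$-torsor over $\Proj R(E)$. Thus $R$ has an isolated singularity exactly when all the superschemes $\Proj R(E)$ are smooth. This class contains the algebras $\Sym(P)$ with $P$ homogeneous, and is closed under Veronese subalgebras and Segre products.

It is also closed under blowing up. Suppose that $R$ and $R/J$ both belong to it. By Theorem~\ref{thm:main}, $J$ is generated in degrees $\le m$ for some $m$. For $e>m$, let $B \subset R$ be the subalgebra generated by $J_e=R_1J_{e-1}$. Then $\Proj B(E)$ is covered by the charts $xg \ne 0$, with $x \in R_1(E)$ and $g \in J_{e-1}(E)$ even. The coordinate ring of such a chart is generated by the fractions $x'/x$ and $g'/g$. These are the standard charts of the blow-up along $J$, which is smooth. So $B$ has an isolated singularity.

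For a concrete case, fix $r \ge 2$, let $R=\Sym(\Sym^r \bV)$, and let $J$ be the ideal of the Veronese variety, which is generated by quadrics. The cubics in $J$ generate a tca $B$ with generators of polynomial degree $3r$, and $B(\bC^n)$ has Krull dimension $\binom{n+r-1}{r}$ for $n \ge 2$. Theorems~\ref{thm:main} and~\ref{thm:sqrt} apply to $B$ for every $r$.

\subsection{Optimality of Theorem~\ref{thm:sqrt}} \label{ss:sharp}

Take $P=\Sym^2\bV$ and $R=\bigoplus_m \Sym^{2m}\bV$. By \cite{JPW}, $\Tor^A_i(R,\bC)$ is the sum of the $\bS_{\lambda}$ over self-conjugate partitions $\lambda$ whose diagonal has even length $s$ and whose size is $2i+s$. The $s \times s$ square occurs for $i=s(s-1)/2$, in degree $2i+s \ge 2i+\sqrt{2i}$.

\subsection{The role of super vector spaces}

Ordinary vector spaces can miss the geometry of a tca completely. For example, $R=\bigoplus_m \lw^{2m}\bV$ has infinite length, although the origin is the only point of each $R(\bC^n)$; see \cite{Sn2}. Proposition~\ref{prop:null} thus fails if one tests only on ordinary spaces. This is why our definition of an isolated singularity involves all super vector spaces.

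\end{document}
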